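\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\newenvironment{remarks}{\begin{trivlist}\item[]{\bf Remarks.}}{\end{trivlist}}
\newenvironment{proof}{\begin{trivlist}\item[]{\bf Proof.}}{\hfill$\Box$\end{trivlist}}
\renewcommand{\thesubsection}{\arabic{subsection}}
\newcommand{\me}{{\mathbb E}}
\newcommand{\pr}{{\mathbb P}}
\newcommand{\rz}{{\mathbb R}}
\newcommand{\dd}{{\rm d}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\section*{Scaling limits for the number of ancestors in a population under selection}

\begin{abstract}
\noindent In the $N$-particle branching Brownian motion the leftmost particle is removed at every birth. We determine the asymptotics of the block counting process of its genealogy for all sample sizes $n\to\infty$, up to the entire population. The number of ancestors follows an explicit scaling function. For $\log n\le(\log N)^{3/4}$ its logarithm fluctuates around this scaling like an Ornstein--Uhlenbeck type process. The scaling agrees with that of the Bolthausen--Sznitman coalescent as long as $\log n=o(\sqrt{\log N})$, and this threshold is sharp. Far in the past the entire population has as many ancestors as a Bolthausen--Sznitman sample of size $N^{2/e^2}$. In particular, the age of its most recent common ancestor, in units of $(\log N)^3/\pi^2$, is $\log\log N+\log2-2$ plus an asymptotically Gumbel distributed term. The results hold for arbitrary initial configurations. The proof uses duality with a neutral marker, product martingales, and the approximate exchangeability of neighboring particles.

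\vspace{2mm}
\noindent Keywords: Block counting process; Bolthausen--Sznitman coalescent; branching Brownian motion; most recent common ancestor; Ornstein--Uhlenbeck type process; selection

\vspace{2mm}
\noindent 2020 Mathematics Subject Classification: Primary 60J90, 60J80; Secondary 60K35, 92D15
\end{abstract}

\subsection{Introduction}

The Bolthausen--Sznitman coalescent \cite{bs} is the $\Lambda$-coalescent for which $\Lambda$ is uniform on $[0,1]$. It stays infinite, and its behavior for large samples is well understood. Started from $n$ blocks it has about $n^{e^{-t}}$ blocks at time $t$ \cite{baur,gm}. Its block counting process, divided by $n^{e^{-t}}$, converges to the Mittag--Leffler process \cite{m15}, and its absorption time minus $\log\log n$ is asymptotically Gumbel distributed \cite{gm}. M\"ohle and Vetter \cite{mv} found scaling limits of this kind for a whole class of $\Xi$-coalescents. Let $\gamma(k)$ be the mean rate at which blocks are lost when there are $k$ of them, and let $v(n,\cdot)$ solve $v'=-\gamma(v)$ with initial value $n$. Under a regularity and a curvature condition they prove that the logarithm of the number of blocks, centered by $\log v(n,t)$, converges to an Ornstein--Uhlenbeck type process.

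Much of the interest in such coalescents comes from natural selection. Brunet, Derrida, Mueller and Munier \cite{bdmm} predicted that, if only the $N$ fittest individuals of a branching population are kept, then the genealogy is the Bolthausen--Sznitman coalescent on the time scale $(\log N)^3$. The standard model in continuous time is the $N$-particle branching Brownian motion ($N$-BBM). Berestycki, Berestycki and Schweinsberg \cite{bbs13} proved the prediction when selection is replaced by absorption at a straight line. Other selection models are treated in \cite{cm,schweinsberg}. For the $N$-BBM itself Maillard \cite{maillard} obtained the fluctuations of the position of the population, by couplings which do not preserve the genealogy.

These genealogical results concern samples of fixed size, whereas the scaling limits above concern $n\to\infty$. In a population with $N$ members the two limits compete. Since the limiting coalescent stays infinite, a theorem for fixed $n$ does not tell how large a sample may be, how many ancestors the population has, or when its most recent common ancestor lived. The present work answers these three questions for the $N$-BBM.

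The answers take the form found in \cite{mv}, with a rate function $\gamma_N$ that depends on the population size. Theorem \ref{thm1} describes the number of ancestors for every sample size $n\to\infty$, $n\le N$, from the sampling time back to the root of the tree. Theorem \ref{thm2} gives the Ornstein--Uhlenbeck type fluctuations and shows that the Bolthausen--Sznitman scaling breaks down when $\log n$ is of order $\sqrt{\log N}$. Theorem \ref{thm3} gives the limit law of the time back to the most recent common ancestor. No convergence result for fixed samples is used.

Several tools are taken from earlier work. Moment estimates in strips and sine-weighted sums are used as in \cite{bbs13,kesten}, product martingales as in \cite{neveu}, and the monotone coupling as in \cite{bg,maillard}. The appearance of stable laws reflects the link with Neveu's branching process found in \cite{blg}. The differential equation behind $\gamma_N$ is of the type derived heuristically by Derrida and Simon \cite{ds} for survival in front of an absorbing wall. The main external input is the asymptotics of the near-critical survival probability from \cite{bbs11}. The difficulty specific to the $N$-BBM is that particles are removed at a random position, which is only known roughly. We show that its unknown effect is the same on any two subpopulations, and hence cancels in their ratio.

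Section \ref{sec_res} contains the results and Section \ref{sec_ex} evaluates them for three choices of the sample size. The proofs follow in Section \ref{sec_proofs}. Estimates on the position of the population and on survival probabilities are collected in the appendix.

\subsection{Results}\label{sec_res}

\subsubsection{The model and the rate function $\gamma_N$}

The $N$-BBM consists of $N$ particles on $\rz$. Independently of each other, they move as standard Brownian motions and split into two at rate $1/2$. At each split the leftmost of the $N+1$ particles is removed. Other branching rates are obtained by Brownian scaling. Put
\[
L\ :=\ \log N,\qquad c_N\ :=\ L^3/\pi^2 .
\]
Start from any configuration. At a deterministic time $t_*\ge L^4$ draw $n\le N$ particles uniformly without replacement. Let $K_t^{(n)}$ be the number of particles at time $t_*-tc_N$ that have a descendant in the sample. We call $(K_t^{(n)})_{t}$ the block counting process. The initial configuration, $t_*$ and $n$ may depend on $N$ in any way, so the stationary process is included. All limits are taken as $N\to\infty$.

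The role of the rate function is played by
\[
\gamma_N(x)\ :=\ x\,\sigma(\log x),\quad 1\le x<N,\qquad\mbox{where}\quad
\sigma(z)\ :=\ \frac L2\bigg(\frac1{(1-z/L)^2}-1\bigg).
\]
If $\log x=o(L)$, then $\gamma_N(x)\sim x\log x$, which is the growth of the rate function of the Bolthausen--Sznitman coalescent. Larger numbers of lineages merge faster.

\subsubsection{The scaling function}

For $1<x\le N$ and $t\ge0$ define $v(x,t)\in(1,x]$ by $\int_{v(x,t)}^x\dd u/\gamma_N(u)=t$.

\begin{lemma}\label{lem_v}
Let $\chi(z):=ze^{-2z/L}/(1-z/(2L))$, $0\le z\le L$. Then $\chi$ is strictly increasing, $\chi(z)/z$ is decreasing, $\chi(L)=2L/e^2$ and $\chi(z)=z-3z^2/(2L)+O(z^3/L^2)$. The function $v$ is well defined, and
\begin{equation}\label{eq_v}
\chi(\log v(x,t))\ =\ e^{-t}\chi(\log x).
\end{equation}
\end{lemma}

\subsubsection{Results concerning the block counting process}

\begin{theorem}\label{thm1}
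Let $n=n_N\to\infty$ with $n\le N$, and let $t=t_N\ge0$.
\begin{enumerate}
\item[(i)] If $v(n,t)\to\infty$, then $\log K_t^{(n)}/\log v(n,t)\to1$ in probability.
\item[(ii)] If $v(n,t)\to x\in(1,\infty)$, then $\pr(K_t^{(n)}=k)\to x^{-1}(1-x^{-1})^{k-1}$ for all $k\ge1$.
\end{enumerate}
\end{theorem}

For $0<\beta\le1$ let $S_\beta$ denote a positive random variable with $\me e^{-\theta S_\beta}=\exp(-\theta^\beta)$. The Mittag--Leffler process $\widetilde X$ is the Markov process with $\widetilde X_0=1$ which moves in time $s$ from $x$ to $(x/S_\beta)^\beta$, where $\beta=e^{-s}$. Up to a deterministic shift, $\log\widetilde X$ is the Ornstein--Uhlenbeck type process that \cite{mv} associates with the Bolthausen--Sznitman coalescent.

\begin{theorem}\label{thm2}
Let $n=n_N\to\infty$ with $\log n\le(\log N)^{3/4}$. Then the finite-dimensional distributions of $(\log K_t^{(n)}-\log v(n,t))_{t\ge0}$ converge to those of $\log\widetilde X$. In this statement $v(n,t)$ can be replaced by $n^{e^{-t}}$ if and only if $\log n=o(\sqrt{\log N})$.
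\end{theorem}

\subsubsection{Results concerning the most recent common ancestor}

Let $\tau_n:=c_N\inf\{t:K_t^{(n)}=1\}$, with $\inf\emptyset:=\infty$, be the age of the most recent common ancestor of the sample.

\begin{theorem}\label{thm3}
Let $n=n_N\to\infty$ with $n\le N$. Then $\tau_n/c_N-\log\chi(\log n)$ converges in distribution to the standard Gumbel law. In particular, for the entire population,
\[
\lim_{N\to\infty}\pr\bigg(\frac{\pi^2\tau_N}{(\log N)^3}-\log\log N\le x\bigg)\ =\ \exp(-2e^{-2-x}),\qquad x\in\rz .
\]
\end{theorem}

\begin{remarks}
\begin{enumerate}
\item Comparison with \cite{gm} shows that $\exp(\chi(\log n))$ acts as an effective sample size. It never exceeds $N^{2/e^2}$.
\item For $\log n>(\log N)^{3/4}$ and fixed $t$ we obtain the law of large numbers of Theorem \ref{thm1}, but not the fluctuations. The exponent $3/4$ has no special meaning.
\end{enumerate}
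\end{remarks}

\subsubsection{Duality}

Fix $0<t_1<\cdots<t_d$ and $y_1,\ldots,y_d\in(0,1)$. Give all particles the color $B$. At time $t_*-t_ic_N$ let each particle take the color $A$ with probability $y_i$, independently of everything else. Colors are inherited and do not affect the dynamics. Conditioning on the genealogy gives the usual moment duality
\begin{equation}\label{eq_dual}
\me\prod_{i=1}^d(1-y_i)^{K_{t_i}^{(n)}}\ =\ \pr(\mbox{the sample contains no particle of color $A$}).
\end{equation}
The theorems are thereby reduced to following the frequency of $A$ over the whole range from $1$ down to $1/N$.

\subsection{Examples}\label{sec_ex}

\begin{example}\rm (entire population)
For fixed $t$ we have $K_t^{(N)}=N^{x(t)+o(1)}$ in probability, where $x=x(t)\in(0,1]$ solves
\[
\frac{x}{2-x}\,e^{2(1-x)}\ =\ e^{-t}.
\]
As $t\to0$, $1-x(t)\sim(3t/2)^{1/3}$, which reflects Kesten's \cite{kesten} cube root law. As $t\to\infty$, $x(t)\sim2e^{-2}e^{-t}$. A Bolthausen--Sznitman coalescent started from $N$ blocks would give the exponent $e^{-t}$.
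\end{example}

\begin{example}\rm (polynomial samples)
If $n=\lfloor N^a\rfloor$ with $0<a\le1$, then $\tau_n/c_N-\log\log N$ converges to a standard Gumbel variable shifted by $\log(2a/(2-a))-2a$.
\end{example}

\begin{example}\rm (the threshold)
If $\log n\sim a\sqrt{\log N}$ with $a>0$, then $K_t^{(n)}/n^{e^{-t}}$ converges in distribution to $\exp(-\frac32a^2e^{-t}(1-e^{-t}))\widetilde X_t$.
\end{example}

\subsection{Proofs}\label{sec_proofs}

\subsubsection{The scaling function}

\begin{proof} (of Lemma \ref{lem_v})
For $0<z<L$,
\begin{equation}\label{eq_chi}
(\log\chi)'(z)\ =\ \frac1z-\frac2L+\frac1{2L-z}\ =\ \frac{2(L-z)^2}{Lz(2L-z)}\ =\ \frac1{\sigma(z)} .
\end{equation}
This lies between $0$ and $1/z$, which gives both monotonicity claims. The substitution $u=e^z$ gives (\ref{eq_v}). The rest is read off from the formula for $\chi$.
\end{proof}

From now on $\sigma$ and $\chi$ are extended to odd functions.

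\subsubsection{Notation and moment estimates}

Throughout $N$ is large. The positive constants $c,C$ may change from line to line. All estimates are uniform over the initial configurations under consideration. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(L^{-k})$ for every $k$. We freely intersect polynomially many (in $L$) such events. Put
\[
b:=\lceil(\log L)^2\rceil,\quad w:=b^2,\quad\lambda_D:=\frac{\pi^2}{2D^2},\quad\mu_D:=\sqrt{1-2\lambda_D},\quad\lambda:=\lambda_L,\quad\mu:=\mu_L .
\]
Powers of $b$ are $L^{o(1)}$, and $e^{-cb}$ is smaller than every power of $L$. Note that $\sigma(z)=c_N(\lambda_{L-z}-\lambda)$ for $z\ge0$.

We give all particles the drift $-\mu$, which does not change the genealogy. The $N$-BBM is constructed inside the \emph{free process}, in which removed particles go on moving and branching. The particles of the $N$-BBM are called \emph{living}. A particle at $x$ has \emph{weight} $e^{\mu x}$. Let $W_t$ be the total weight and $m_t$ the minimal position of the living particles. A configuration is \emph{centered} if its weight is $N$. This can always be achieved by a translation.

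For the free process started at $x$, the many-to-one formula reads
\begin{equation}\label{eq_m1}
\me\sum_i e^{\mu X_i(t)}F(X_i(s),s\le t)\ =\ e^{\mu x+\lambda t}\,\me F(x+{\cal B}_s,s\le t),
\end{equation}
where ${\cal B}$ is a standard Brownian motion. Hence the sum $M_t$ of the discounted weights $e^{\mu X_i(t)-\lambda t}$ is a martingale. It remains one if lines of descent, together with their terms in $M$, are frozen at stopping times, for example at removal. So in a period of length $L^2$ the expected weight that is removed, or that first reaches a given level, is at most $C$ times the initial weight. If all lines start below $H\ge0$ and are frozen at the latest on reaching $H$, then $\dd\langle M\rangle_t\le2e^HM_t\,\dd t$, so that
\begin{equation}\label{eq_m2}
{\rm Var}(M_t)\ \le\ 2te^HM_0 .
\end{equation}

For $I=(a,a+D)$ put $s_I(x):=\sin(\pi(x-a)/D)1_I(x)$, and let $s_D:=s_{(0,D)}$. Start the free process from particles $x_i$ of total weight $W$, and put $Z_I:=\sum_ie^{\mu x_i}s_I(x_i)$. Let $U_t^I(Q)$ be the weight in $Q$ at time $t$ of the particles whose lines have stayed in $I$. By (\ref{eq_m1}), the sine series of the killed heat kernel and $|\sin k\theta|\le k|\sin\theta|$,
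\begin{equation}\label{eq_s1}
\me U_t^I(\dd y)\ =\ \frac2DZ_Ie^{(\lambda-\lambda_D)t}s_I(y)(1+\epsilon)\,\dd y,\qquad|\epsilon|\le e^{-t/D^2},\quad t\ge D^2/2 .
\end{equation}
If $D\le L$, then $\me U_t^I(\rz)\le CW$ for all $t$. If also $a+D\ge0$, then summing over the splitting time of two lines (the many-to-two formula) gives
\begin{equation}\label{eq_s2}
{\rm Var}(U_t^I(Q))\ \le\ C(1+t)e^{a+D}W,\qquad t\ge0 .
\end{equation}

With the constant $C_0$ of Lemma \ref{lem_tame} in the appendix, let
\[
E_T\ :=\ \{|m_t|+|\log W_t-L|\le C_0b\mbox{ for all }t\le T\}.
\]
A configuration is \emph{tame} if the process started from its centered version satisfies $\pr(E_{L^{5/2}})\ge1-L^{-10}$. By Lemma \ref{lem_tame}, the configuration at any deterministic time $s\ge4L^2$ is tame w.o.p.

Now consider a configuration with the two colors $A$ and $B$, and center it. Let $N^j$ be the number and $W^j$ the weight of the particles of color $j$, and define
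\[
h_j\ :=\ \log W^j,\qquad Z^j\ :=\ \sum_{i\ {\rm of\ color}\ j}e^{\mu x_i}s_{h_j}(x_i),\qquad z\ :=\ \log(Z^B/Z^A).
\]
The configuration is \emph{regular} if it is tame, $W^j\le L^{0.01}Z^j$ for both colors, and $|z|\le L^{0.8}$. In this case $\max_j\log Z^j=L+O(\log L)$ and $L-2L^{0.8}\le h_j\le L$.

\subsubsection{Exchanging neighboring particles}

Put $\ell:=L/b$, and divide $J:=[\ell,2\ell)$ into $\lceil e^{b^2}\rceil$ \emph{cells} of equal length. The next lemma says that the future hardly distinguishes between particles in the same cell.

\begin{lemma}\label{lem_swap}
Start from a configuration of weight at most $Ne^{Cb}$. Let ${\cal J}$ be the set of particles in $J$, let $S\subseteq{\cal J}$, and let $p_i$ be the proportion of $S$ in the cell of $i\in{\cal J}$. Assume that $p_i\le p$ for all $i$, where $p\ge N^{-1/20}$. Let $f_i\ge0$ be a functional, the same for all $i\in{\cal J}$, of the paths of the living descendants of $i$ from time $1$ on, including their removal times. Then w.o.p.\ the inequalities
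\begin{equation}\label{eq_f}
\max_if_i\le N^{4/5},\qquad\sum_if_i\le Ne^{Cb}
\end{equation}
imply that $|\sum_i(1_S(i)-p_i)f_i|\le e^{-b^2/5}pN$.
\end{lemma}

\begin{proof}
Replace all $f_i$ by $0$ if (\ref{eq_f}) fails. Let $x$ be the vector of initial positions. Let $\varpi$ be a permutation of ${\cal J}$ which preserves the cells and moves at most four labels, and put $x_i':=x_{\varpi i}$ on ${\cal J}$ and $x_i':=x_i$ otherwise. Consider the event that, in the free process during $[0,L^{-2}]$, there are at most $N/4$ splits, no line oscillates by more than $1$, and each moved label has at most $L$ descendants. Its complement has probability at most $N^{-10}$. More than $N/2$ particles start below $\ell/2$, so on this event all removals during $[0,L^{-2}]$ occur below $\ell/2+1$.

Start a second process from $x'$ with the same trees and Brownian increments, and give the descendants of each moved label $i$ the extra drift $(x_i-x_i')L^2$ during $[0,L^{-2}]$. On the above event the two processes have the same removals and coincide from time $L^{-2}$ on. The extra drift is at most $L^3e^{-b^2}$ and acts on at most $8L$ edges. Hence, on this event, the Girsanov density lies within $1\pm e^{-b^2/2}$. Without the extra drift, the second process is a relabeling of the first. It follows that
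\[
\me f_if_k\ \le\ (1+2e^{-b^2/2})\,\me f_{\varpi i}f_{\varpi k}+N^{-8}.
\]
For $i\ne k$ let $e_{ik}$ be the average of $\me f_{i'}f_{k'}$ over all $i'\ne k'$ in the cells of $i$ and $k$. We have shown that $\me f_if_k=(1+O(e^{-b^2/2}))e_{ik}+O(N^{-8})$.

The numbers $a_i:=1_S(i)-p_i$ sum to zero over each cell. Therefore $\sum_{i\ne k}a_ia_ke_{ik}\le0$. The average of $|a_i|$ over a cell is at most $2p$. Consequently
\[
\me\Big(\sum_ia_if_i\Big)^2\ \le\ \me\sum_if_i^2+Ce^{-b^2/2}p^2\,\me\Big(\sum_if_i\Big)^2+1\ \le\ e^{Cb}\big(N^{9/5}+e^{-b^2/2}p^2N^2\big).
\]
Chebyshev's inequality gives the claim.
\end{proof}

\subsubsection{Two colors during one time step}

Put $\delta:=L^{-1/200}$. The following proposition is the core of the proof.

\begin{proposition}\label{prop_step}
There is a sequence $\varepsilon_N\to0$ with the following property. Start from a regular configuration, let $T\in[L^{2.1},2L^{2.1}]$, and put $\alpha:=T/c_N$ and $\beta:=e^{-\alpha}$. Denote by $z'$ the value of $z$ at time $T$. There are an event $G$ and positive random variables $\xi_A,\xi_B$, determined by the free process up to time $T$, such that the following holds.
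\begin{enumerate}
\item[(i)] $\pr(G^c)\le\alpha\delta$. On $G$ we have $|z'-z|\le Cb$, and the configuration at time $T$ is tame and satisfies $W^j\le L^{0.01}Z^j$ for both colors.
\item[(ii)] With probability $1-o(1)$, the configuration at time $T$ satisfies $W^j\le bZ^j$ for both colors and $\log(N^B/N^A)=z'+o(1)$.
\item[(iii)] $\me\big(|\chi(z')-e^\alpha\chi(z)-\log(\xi_B/\xi_A)|\,1_G\big)\le\alpha\delta$.
\item[(iv)] For all $\theta_A,\theta_B\ge0$, with $\Theta:=\theta_A^\beta+\theta_B^\beta$,
\[
\exp(-e^{\alpha\varepsilon_N}\Theta)-\alpha\delta\ \le\ \me e^{-\theta_A\xi_A-\theta_B\xi_B}\ \le\ \exp(-e^{-\alpha\varepsilon_N}\Theta)+\alpha\delta .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The configuration at time $0$ is centered, and $W^j,Z^j,h_j$ refer to it. Note that $\alpha$ is of order $L^{-0.9}$. We work on the event $G_0$ on which $E_T$ occurs, the final configuration is tame, and all statements shown below to hold w.o.p.\ are true. Thus $\pr(G_0^c)\le2L^{-10}$.

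\textbf{Part 1} (the profile). Fix a color $j$ and write $h=h_j$. Let $I^-:=(w,h-w)$ and $I^+:=(-w,h+w)$, and let $U^\pm$ be the corresponding measures for the free descendants of color $j$. By (\ref{eq_m1}) and (\ref{eq_s1}), $\me U_t^+(\rz)\le CW^j$ for $t\le T$. The expected weight leaving $I^+$ at $h+w$ before time $T$ is thus at most $CL^{0.1}e^h$, so w.o.p.\ no line does this. On $E_T$ all removals occur in $(-w,w)$. Hence the weight measure $\nu_t^j$ of the living particles of color $j$ satisfies $U_t^-\le\nu_t^j\le U_t^+$.

Let $r:=L^2/b^6$ and ${\cal G}:=\{T,T-r,T-2r,\ldots\}\cap[bL^2,T]$. This grid has $L^{0.1+o(1)}$ points. We have $\|s_{I^\pm}-s_h\|_\infty\le Cw/L$ and $|\lambda_{h\pm2w}-\lambda_h|T\le C\alpha w$. By regularity and (\ref{eq_s1}), for $t\in{\cal G}$ both $\me U_t^\pm$ have on $I^+$ a density of the form
\[
Z^je^{-(\lambda_h-\lambda)t}\,\frac2h\,\big(s_h(y)+O(\alpha w)\big).
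\]
Therefore $\Delta_t^j:=(U_t^+-U_t^-)(\rz)/Z^j$ satisfies
\begin{equation}\label{eq_delta}
\me\Delta_t^j\ \le\ C\alpha w,
\end{equation}
and $\Delta_t^j\le e^b$ w.o.p. By (\ref{eq_s2}), w.o.p.\ the $U_t^-$-measure of each interval $[k,k+1)$, $k$ an integer, is within $e^{-w/4}Z^j$ of its mean. So for all $t\in{\cal G}$ and all bounded Lipschitz functions $g$,
\begin{equation}\label{eq_profile}
\frac1{Z^j}\int g\,\dd\nu_t^j\ =\ e^{-(\lambda_h-\lambda)t}\,\frac2h\int gs_h\,\dd y+O\big(\|g\|_\infty(\alpha w+\Delta_t^j)+\|g'\|_\infty\big).
\end{equation}
If $g\ge0$, then the lower bound holds without $\Delta_t^j$. Note also that $(\lambda_h-\lambda)T\le CL^{-0.1}$.

Centering at time $T$ is a translation by $O(b)$, and the new value of $h_j$ is $h+O(b)$. Let $Z_T^j$ be the new value of $Z^j$ multiplied by $W_T/N$, that is, expressed in the old coordinates. With the constant $c_*$ of Lemma \ref{lem_wave} in the appendix, put
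\[
D_j\ :=\ \log(c_*LZ^j)+2w\ =\ h_j+O(w),\qquad\zeta_j\ :=\ e^{(\lambda_{D_j}-\lambda)T}Z_T^j/Z^j .
\]
By (\ref{eq_profile}),
\begin{equation}\label{eq_zeta}
1-C\alpha w\ \le\ \zeta_j\ \le\ 1+C(\alpha w+\Delta_T^j),\qquad\nu_t^j(\rz)\ \le\ C(1+\Delta_t^j)Z^j\quad(t\in{\cal G}).
\end{equation}
Let $G$ be the part of $G_0$ on which $\nu_T^j(\rz)\le L^{0.01}Z_T^j$ for both colors. Then $\pr(G^c)\le C\alpha wL^{-0.01}$ by (\ref{eq_delta}), and (i) follows.

\textbf{Part 2} (both colors suffer the same loss). Let ${\cal T}$ be the event that $\Delta_t^j\le L^{-0.2}$ for all $t\in{\cal G}$ and both colors. By (\ref{eq_delta}), $\pr({\cal T}^c)\le L^{-1/2}$. Put $Y_j:=Z^j/(Z^A+Z^B)$. We claim that w.o.p., on ${\cal T}$, for all $s$ with $s,s-r\in{\cal G}$,
\begin{equation}\label{eq_cells}
\mbox{color $j$ has proportion $Y_j(1+O(L^{-0.09}))$ in every cell at time $s$.}
\end{equation}
Condition on time $s-r$, and consider the free descendants of the living particles of color $j$ which lie in a given cell at time $s$. Those whose lines stay in $(\ell/2,3\ell)$ are living on $E_T$, and by (\ref{eq_s2}) their weight has variance at most $N^{1+o(1)}$. Since $\ell^2/r=b^4$, the others have expected weight at most $e^{-cb^4}Z^j$. Hence, except with probability $e^{-cb^4}$, the living weight of color $j$ in the cell is within $e^{-cb^4}Z^j$ of the integral over the cell of
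\[
y\ \mapsto\ e^{\lambda r}\int\varphi_r(y-x)\,\nu_{s-r}^j(\dd x),
\]
where $\varphi_r$ is the centered Gaussian density with variance $r$. The exceptional probabilities can be summed over all cells. On ${\cal T}$, by (\ref{eq_profile}), this function equals
\[
2e^{\lambda r}Z^jL^{-1}\big((\varphi_r*s_L)(y)+O(L^{-0.1})\big).
\]
Since $\varphi_r*s_L\ge c/b$ on $J$, (\ref{eq_cells}) follows.

Give a removal at position $x$ the \emph{value} $e^{\mu x}\pi(x+2w)^+/L$. Let $\rho_jZ^j$ be the total value of the removals of color $j$ during $[0,T]$. Write $\rho_j=\rho_j'+\rho_j''$, where $\rho_j'$ accounts for the removals before time $(b+2)L^2$. Then
\begin{equation}\label{eq_early}
\me(\rho_j'1_{G_0})\ \le\ C\,\frac wL\,b\,\frac{W^j}{Z^j}\ \le\ \alpha L^{-0.08}.
\end{equation}

We treat two kinds of \emph{end points}, separately but by the same argument:
\begin{enumerate}
\item[(a)] the removals during $[(b+2)L^2,T]$, with their values;
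\item[(b)] the living particles below $\ell/2$ at time $T$, each with value $1$.
\end{enumerate}
On $E_T$ every end point lies below $\ell/2$, and its value is at most $e^{Cb}$ times its weight. For an end point at time $t$, let $s$ be the last time in ${\cal G}\cap[t-L^2,t-1]$ at which its ancestor lies in $J$, and let $i$ be this ancestor. If $s$ exists and the line stays below $L/2$ during $[s+1,t]$, we \emph{assign} the end point to $(s,i)$. Let $f_{s,i}$ be the total value assigned to $(s,i)$.

The line of an unassigned end point either oscillates by at least $\ell/2$ within time $r+1$, somewhere in $[t-L^2,t]$, or lies in $[-w,\ell]$ at all times of ${\cal G}\cap[t-L^2,t-1]$. For Brownian motion these events have probability at most $e^{-cb^4}$ and $e^{-cb^2}$. For the second bound, look at grid times about $\ell^2$ apart. Apply (\ref{eq_m1}) on overlapping periods of length $2L^2$, noting that the weight of a removed particle is at most the expected weight of its free descendants. It follows that w.o.p.\ the unassigned end points of color $j$ have total value at most $e^{-cb^2}Z^j$.

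W.o.p.\ no line travels from $J$ to $L/2$ in the unit of time after a grid time. Apply (\ref{eq_m2}) with $H=L/2$ on $[s,s+L^2]$, with freezing at removal, to each particle in $J$ and to all those of one color together. The variances sum to at most $N^{3/2+o(1)}$. So w.o.p.\ the $f_{s,i}$ satisfy (\ref{eq_f}) for each $s$. In case (a) their sum over the particles $i$ of color $j$ is moreover at most $C(w/L)\nu_s^j(\rz)$. With (\ref{eq_zeta}) this gives
\begin{equation}\label{eq_late}
\rho_j''\ \le\ \alpha L^{o(1)}+\frac{Cw}L\sum_{s\in{\cal G}}\Delta_s^j,
\end{equation}
and the last term has mean at most $\alpha^2L^{o(1)}$. In particular $\me(\rho_j1_{G_0})\le\alpha L^{o(1)}$.

Now apply Lemma \ref{lem_swap} at each grid time at which (\ref{eq_cells}) holds, with $p=2Y_j$. W.o.p., on ${\cal T}$, the total value of the end points of color $j$ is
\begin{equation}\label{eq_mix}
Y_j(1+O(L^{-0.09}))\sum_{s,i}f_{s,i}+O(e^{-cb^2}Z^j).
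\end{equation}
In case (b), at most $e^{-\ell/3}\nu_T^j(\rz)$ particles of color $j$ lie above $\ell/2$. So (\ref{eq_mix}) shows that $N^j=Y_jN(1+o(1))$ at time $T$. On ${\cal T}$ we also have $\zeta_j=1+O(L^{-0.2})$ and $z'=z+o(1)$. Together with (\ref{eq_zeta}) this proves (ii).

In case (a), (\ref{eq_mix}) shows that $\rho_A''=\rho_B''(1+O(L^{-0.09}))+O(e^{-cb^2})$ on ${\cal T}$. On ${\cal T}^c$ we use (\ref{eq_late}). Together with (\ref{eq_early}) and $\zeta_j\ge1/2$ we obtain
\begin{equation}\label{eq_same}
\me\Big(\Big|\frac{\rho_A}{\zeta_A}-\frac{\rho_B}{\zeta_B}\Big|\,1_G\Big)\ \le\ \alpha L^{-0.07}.
\end{equation}

\textbf{Part 3} (the recursion). Define $\xi_j:=\zeta_j+\rho_j$ on $G$ and $\xi_j:=1$ otherwise. Since $D_B-D_A=z$ and $\max_jD_j=L+O(w)$,
\[
z'\ =\ z+(\lambda_{D_A}-\lambda_{D_B})T+\log\frac{\zeta_B}{\zeta_A}\ =\ z+\alpha\sigma(z)+\log\frac{\zeta_B}{\zeta_A}+O(\alpha wL^{-0.2}).
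\]
On $[-2L^{0.8},2L^{0.8}]$ the derivative $\chi'$ equals $1+O(L^{-0.2})$ and has Lipschitz constant $O(1/L)$. Moreover $\chi'\sigma=\chi$ by (\ref{eq_chi}), and $\alpha^2|z|\le C\alpha L^{-0.1}$. Thus, on $G$,
\[
\chi(z')\ =\ e^\alpha\chi(z)+(1+O(L^{-0.2}))\log\frac{\zeta_B}{\zeta_A}+O(\alpha L^{-0.1}).
\]
By (\ref{eq_delta}) and (\ref{eq_zeta}), $\me(|\log\zeta_j|1_G)\le C\alpha w$. Finally $\log\xi_j-\log\zeta_j=\log(1+\rho_j/\zeta_j)$, so (\ref{eq_same}) allows us to replace $\zeta$ by $\xi$. This proves (iii).

\textbf{Part 4} (the Laplace transform). Let $g_D$ and $A_D$ be as in Lemma \ref{lem_wave}. For each color choose $D=h_j+O(w)$ and put $a(t):=-2w+(\mu_D-\mu)t$. Seen from this line the particles have drift $-\mu_D$. Let $H_t^j$ be the sum of $g_D(x-a(t))$ over the living particles of color $j$, plus the same terms, frozen at the moment of removal, for those removed up to time $t$. A removal does not change $H^j$. By (\ref{eq_ode}) and It\^o's formula, $\exp(-H_t^A-H_t^B)$ is therefore a bounded martingale until a living particle meets its line. This does not happen on $E_T$, so
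\begin{equation}\label{eq_mart}
\me\big(e^{-H_T^A-H_T^B}1_G\big)\ =\ e^{-H_0^A-H_0^B}+O(\pr(G^c)).
\end{equation}

Put $\kappa:=A_De^{2w\mu_D}Z^j$, which equals $e^{D_j-D+o(1)}$. We have $|\mu_D-\mu|\le CL^{-2.2}$ and $\mu_D(\mu-\mu_D)=(\lambda_D-\lambda)(1+O(L^{-2}))$. Lemma \ref{lem_wave} and the bounds $W^j\le L^{0.01}Z^j$ at times $0$ and $T$ give, on $G$,
\begin{eqnarray*}
H_0^j&=&\kappa\,(1+O(L^{-0.98})),\\
H_T^j&=&\kappa e^{(\lambda_D-\lambda_{D_j})T}\big(\zeta_j(1+O(L^{-0.98}))+\rho_j(1+O(L^{-0.1}))\big).
\end{eqnarray*}
For the term $\rho_j$ we used that removals occur at a distance between $w$ and $3w$ from the line.

Let $\theta_j\in[L^{-2},b]$. By continuity we can choose $D=D_j-\log\theta_j+o(1)$ such that $\kappa e^{(\lambda_D-\lambda_{D_j})T}=\theta_j$. Then
\[
(\lambda_D-\lambda_{D_j})T\ =\ \alpha(1+O(L^{-0.2}))(D_j-D)\ =\ \alpha\log\theta_j+o(\alpha),
\]
so $H_0^j=\theta_j^\beta e^{o(\alpha)}$, uniformly in $\theta_j$. Replacing $H_T^j$ by $\theta_j\xi_j$ changes the left-hand side of (\ref{eq_mart}) by at most $CL^{-0.98}+CbL^{-0.1}\me(\rho_j1_G)=o(\alpha\delta)$. This proves (iv), with $o(\alpha\delta)$ in place of $\alpha\delta$, for $\theta_j\in[L^{-2},b]$. Omitting a color from the martingale covers $\theta_j=0$. All other values follow by monotonicity, because $L^{-2\beta}$ and $e^{-b/2}$ are $o(\alpha\delta)$.
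\end{proof}

\subsubsection{Two colors during many time steps}

In this subsection $L^{2.1}/c_N\le t\le b$, and a uniform sample of size $n\ge2$ is drawn at time $tc_N$. We begin with a color that is too rare for Proposition \ref{prop_step}. Its logarithmic frequency is essentially deterministic.

\begin{lemma}\label{lem_rare}
Fix $\varepsilon\in(0,1)$. Start from a tame centered configuration, and let $z\in[L^{0.8}/2,L]$.
\begin{enumerate}
\item[(i)] If $W^j\le e^{L-z+b}$ and $e^t\chi(z)\ge(1+\varepsilon)\chi(\log n)$, then with probability $1-o(1)$ the sample does not contain color $j$.
\item[(ii)] If color $j$ has weight at least $e^{L-z-b}$ in $[L^{0.9},L-z-2L^{0.9}]$ and $e^t\chi(z)\le(1-\varepsilon)\chi(\log n)$, then with probability $1-o(1)$ the sample contains color $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $d\in(0,1/4)$, depending only on $\varepsilon$, such that $\chi((1-2d)L)\ge(1-\varepsilon/4)\chi(L)$ and $\sigma((1-d)L)\ge8L/\varepsilon$. Constants may depend on $d$. Divide $[0,tc_N]$ into at most $b\sqrt L$ steps of equal length $T\in[L^{2.1},L^{5/2}]$, and put $\alpha:=T/c_N$. Center the configuration at the beginning of each step. With probability $1-o(1)$ the event $E_T$ occurs in all steps. For a large constant $C_1$ define
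\[
z_0^\pm\ :=\ z\pm b,\qquad z_{i+1}^\pm\ :=\ z_i^\pm+\alpha\,\sigma\big(z_i^\pm\wedge(1-d)L\big)\pm C_1b .
\]
These numbers exceed $L^{0.8}/4$. As long as $z_i^\pm\le(1-d)L$, the next step increases $\log\chi(z_i^\pm)$ by $\alpha+O(\alpha^2+bL^{-0.8})$, by (\ref{eq_chi}). So, up to the first passage above $(1-d)L$,
\begin{equation}\label{eq_euler}
\chi(z_i^\pm)\ =\ e^{i\alpha}\chi(z)(1+o(1)).
\end{equation}

(i) We show by induction that color $j$ has weight at most $e^{L-z_i^-}$ after $i$ steps. Let $h:=L-(z_i^-\wedge(1-d)L)$. As in Part 1 above, w.o.p.\ its living lines stay in $(-w,h+w)$ during the next step. Since $(\lambda_{h+2w}-\lambda)T=\alpha\sigma(L-h)+O(1)$, the bound for $i+1$ follows w.o.p.\ from (\ref{eq_s1}) and Markov's inequality.

Let $z^-$ be the final value of the sequence. The final frequency of color $j$ is at most $e^{-z^-+Cb}$, so it suffices to show that $z^--\log n\ge cL^{0.8}$. If the sequence does not pass $(1-d)L$, then (\ref{eq_euler}) and Lemma \ref{lem_v} give $z^-\ge(1+\varepsilon/2)\log n$, which is enough. If it does and $\log n\le(1-2d)L$, the claim is clear. In the remaining case, (\ref{eq_euler}) and the choice of $d$ show that a time of at least $\varepsilon c_N/4$ is left after the passage. Then $z^-\ge2L$.

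(ii) By (\ref{eq_euler}), $z_i^+$ stays below $(1-2d)L$, and its final value $z^+$ is at most $(1-\varepsilon/2)\log n$. We show by induction that after $i$ steps color $j$ has weight at least $e^h$ in $[L^{0.9},h-L^{0.9}]$, where $h:=L-z_i^+$. Keep a subset of these particles with weight in $[e^h,2e^h]$, and follow their lines in $I:=(w,h-b\sqrt L)$. On $E_T$ none of these lines is removed. By (\ref{eq_s1}), their expected weight at time $T$ in each of the intervals $[h/3,2h/3]$ and $[w+1,w+2]$ is at least
\[
e^{h-\alpha\sigma(z_i^+)-Cb}\ \ge\ e^{h-C\sqrt L}.
\]
By (\ref{eq_s2}) the variance is at most $L^3e^{2h-b\sqrt L}$, so w.o.p.\ both weights exceed half their means. The first interval gives the induction step. The second shows that the final frequency of color $j$ is at least $e^{-z^+-2w}\ge n^{-1+\varepsilon/4}$.
\end{proof}

\begin{proposition}\label{prop_many}
Start from a regular configuration with $z=z_0$. There are positive random variables $V^A,V^B$ such that
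\begin{equation}\label{eq_V}
\sup_{\theta_A,\theta_B\ge0}\Big|\me e^{-\theta_AV^A-\theta_BV^B}-\exp\big(-\theta_A^{e^{-t}}-\theta_B^{e^{-t}}\big)\Big|\ \to\ 0
\end{equation}
and such that $\Gamma:=\chi(z_0)+e^{-t}\log(V^B/V^A)$ has the following properties.
\begin{enumerate}
\item[(i)] Let $n\to\infty$, $\varepsilon\in(0,1)$ and $v:=v(n,t)$. With probability $1-o(1)$, the sample does not contain color $A$ if $\Gamma\ge(1+\varepsilon)\chi(\log v)+\varepsilon$, and it does if $\Gamma\le(1-\varepsilon)\chi(\log v)-\varepsilon$.
\item[(ii)] Let $t$ be fixed and $|z_0|\le2L^{3/4}$. With probability $1-o(1)$, the final configuration is tame and satisfies $W^j\le bZ^j$ for both colors, $\chi(z)=e^t\Gamma+o(1)$ and $\log(N^B/N^A)=z+o(1)$.
\end{enumerate}
\end{proposition}

Taking $\theta_j=x^{\pm e^t}$ in (\ref{eq_V}), with $x$ large, shows that $e^{-t}\log V^j$ is tight. Hence $\Gamma-\chi(z_0)$ is tight.

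\begin{proof} (of Proposition \ref{prop_many})
Divide $[0,tc_N]$ into $k$ steps of equal length $T\in[L^{2.1},2L^{2.1}]$, so that $k\alpha=t$. Let $z_i$ be the value of $z$ after step $i$. Let $\iota$ be the first step in which the event $G$ fails or after which $|z_i|>L^{0.8}$, and put $\iota:=k$ if there is none. The probability that $G$ fails in one of the steps up to $\iota$ is at most $t\delta=o(1)$. For $i\le\iota$ let $\xi_{j,i}$ be the variables of Proposition \ref{prop_step} in step $i$. For $i>\iota$ let them be independent copies of $S_\beta$. Define
\[
V_0^j:=1,\qquad V_i^j:=(V_{i-1}^j)^{1/\beta}\xi_{j,i},\qquad V^j:=V_k^j .
\]
By Proposition \ref{prop_step} (iv), applied conditionally, $\me\exp(-\sum_j\theta_jV_i^j)$ lies, up to an error $\alpha\delta$, between the two numbers $\me\exp(-e^{\pm\alpha\varepsilon_N}\sum_j\theta_j^\beta V_{i-1}^j)$. Iterating and using $\alpha\sum_{i\ge0}\beta^i\le2$ gives (\ref{eq_V}).

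Multiply the recursion of Proposition \ref{prop_step} (iii) in step $i$ by $e^{-i\alpha}$ and sum over $i\le\iota$. The errors have total mean at most $2\delta$. So
\[
e^{-\iota\alpha}\chi(z_\iota)\ =\ \chi(z_0)+e^{-\iota\alpha}\log(V_\iota^B/V_\iota^A)+o_\pr(1)\ =\ \Gamma-e^{-\iota\alpha}R+o_\pr(1).
\]
Here, given the first $\iota$ steps, $R$ has the law of $\beta'\log(S_{\beta'}/S'_{\beta'})$, where $\beta':=\beta^{k-\iota}$ and $S'_{\beta'}$ is an independent copy of $S_{\beta'}$. These laws are tight, and $R=0$ if $\iota=k$.

On $\{\iota=k\}$ we thus have $\chi(z_k)=e^t(\Gamma+o_\pr(1))$, and Proposition \ref{prop_step} (ii) applies to the last step. Under the first condition in (i), Lemma \ref{lem_v} gives $z_k\ge(1+\varepsilon)\log n$, so $nN^A/N\to0$. Under the second it gives $z_k\le(1-\varepsilon)\log n$, so $nN^A/N\to\infty$. This proves (i) on $\{\iota=k\}$.

On $\{\iota<k\}$ we may assume that $|z_\iota|>L^{0.8}$. Then $R=o_\pr(|\chi(z_\iota)|)$, so
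\begin{equation}\label{eq_exit}
e^{-\iota\alpha}\chi(z_\iota)(1+o_\pr(1))\ =\ \Gamma+o_\pr(1).
\end{equation}
In the situation of (ii) this has probability $o(1)$, which proves (ii).

To finish (i), let $j$ be the color with the smaller $Z^j$ after step $\iota$. Then $\log Z^j$ and $h_j$ equal $L-|z_\iota|+O(\log L)$. Particles outside $[L^{0.9},L-|z_\iota|-2L^{0.9}]$ contribute at most $CL^{-0.1}W^j\le Z^j/2$ to $Z^j$. So both weight conditions of Lemma \ref{lem_rare} hold with $z=|z_\iota|$. If $j=A$, then (i) follows from (\ref{eq_exit}) and this lemma, with $\varepsilon/2$ and the remaining time $t-\iota\alpha$. If $j=B$, then $\Gamma<\varepsilon$ by (\ref{eq_exit}). In this case Lemma \ref{lem_rare} (i), applied to color $B$ and a subsample of size two, shows that the sample contains color $A$.
\end{proof}

\subsubsection{Proofs of the theorems}

It remains to describe the effect of the recoloring in (\ref{eq_dual}).

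\begin{lemma}\label{lem_mark}
Consider a tame configuration in which each color present satisfies $W^j\le bZ^j$, and in which either $A$ is absent or $0\le z\le L^{0.8}$. Put $q:=Z^A/Z^B$, with $q:=0$ if $A$ is absent. Let each particle take color $A$ with probability $y\ge\exp(-L^{0.8}/2)$, where $y$ is bounded away from $1$. With probability $1-o(1)$, the new configuration is regular and has $Z^A/Z^B=(1+o(1))(q+y)/(1-y)$.
\end{lemma}

\begin{proof}
Let $\bar Z$ be defined like $Z^j$, but with $s_L$ in place of $s_{h_j}$. This quantity is additive. For a set of particles with weight $W\ge\exp(L-2L^{0.8})$ we have $|Z-\bar Z|\le CL^{-0.2}W$. Also $Z^B\ge N/(2b)$.

With probability $1-o(1)$ the particles that change color have weight at most $byW^B$. Those above $L-L^{0.9}$ then contribute $o(yZ^B)$ to $\bar Z$. The contribution of the others has mean $yZ^B(1+o(1))$ and variance at most $yN^2e^{-L^{0.9}}=o((yZ^B)^2)$. So the new values of $\bar Z$ for $A$ and $B$ are $(Z^A+yZ^B)(1+o(1))$ and $(1-y)Z^B(1+o(1))$. The new weights are at most $Cb^2$ times these values. The claim follows.
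\end{proof}

\begin{proof} (of Theorem \ref{thm1})
Write $v:=v(n,t)$ and $K:=K_t^{(n)}$. In both parts (\ref{eq_v}) gives $t\le\log L+O(1)\le b$. In (i) we may assume that $t\ge L^{2.1}/c_N$, since for smaller times $K$ lies between its value at that time and $n$. Lemma \ref{lem_tame} applies at time $t_*-tc_N$. We use (\ref{eq_dual}) with $d=1$.

(i) Fix $\varepsilon\in(0,1)$ and define $z$ by $\chi(z)=(1\pm\varepsilon)\chi(\log v)$. Suppose first that the right-hand side is at most $\chi(L)$. Put $y:=e^{-z}$, which tends to $0$. We claim that $\me(1-y)^K$ tends to $1$ for the sign $+$ and to $0$ for the sign $-$.

If $z\le L^{0.8}/2$, this follows from Lemma \ref{lem_mark} and Proposition \ref{prop_many} (i), since $\Gamma=\chi(z)+O_\pr(1)$. If $z>L^{0.8}/2$, it follows from Lemma \ref{lem_rare}. The upper weight condition there holds by Markov's inequality. The lower one is needed only for the sign $-$, in which case $z\le(1-\varepsilon)L$. It then holds by Lemma \ref{lem_tame} and Chebyshev's inequality, applied to the particles in $[L^{0.9},2L^{0.9}]$.

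Therefore $|\chi(\log K)/\chi(\log v)-1|\le\varepsilon$ with probability $1-o(1)$. If $(1+\varepsilon)\chi(\log v)>\chi(L)$, then the upper bound is trivial. The function $x\mapsto\chi(Lx)/L$ does not depend on $N$, is continuous and strictly increasing on $[0,1]$, and has derivative $1$ at $0$. Hence $\log K/\log v\to1$ in probability.

(ii) Now $t\to\infty$. Since $\exp(-u^{e^t})\to1_{\{u<1\}}$ for $u\ne1$, (\ref{eq_V}) shows that $(V^A)^{-e^{-t}}$ and $(V^B)^{-e^{-t}}$ converge jointly to independent standard exponential variables ${\cal E}_A,{\cal E}_B$. Fix $y\in(0,1)$. By Lemma \ref{lem_mark}, $\Gamma$ converges in distribution to $\log((1-y){\cal E}_A/(y{\cal E}_B))$. Proposition \ref{prop_many} (i) gives
\[
\me(1-y)^K\ \to\ \pr\bigg(\frac{(1-y){\cal E}_A}{y{\cal E}_B}>x\bigg)\ =\ \frac{1-y}{1-y+xy}.
\]
This is the generating function, at $1-y$, of the geometric law with mean $x$.
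\end{proof}

\begin{proof} (of Theorem \ref{thm2})
Fix $0<t_1<\cdots<t_d$ and $q_1,\ldots,q_d>0$, and use (\ref{eq_dual}) with $y_i:=q_i/v(n,t_i)\to0$. Its left-hand side is $\me\exp(-\sum_iq_iK_{t_i}^{(n)}/v(n,t_i))+o(1)$. At time $t_*-tc_N$ put $Q:=v(n,t)Z^A/Z^B$, and follow $Q$ forward in time, starting from $0$. As long as $|z|\le L^{0.8}$,
\[
\chi(z)\ =\ \chi(\log v(n,t))-(1+o(1))\log Q .
\]
By Lemmas \ref{lem_mark} and \ref{lem_tame}, the recoloring with index $i$ turns $Q$ into $(Q+q_i)(1+o_\pr(1))$. By Proposition \ref{prop_many} (ii) and (\ref{eq_v}), a period of length $sc_N$ without recoloring turns $Q$ into $Q^{e^s}(V^A/V^B)(1+o_\pr(1))$.

These statements are uniform in the configuration. By the Markov property, the final value of $Q$ converges in distribution to the variable $Q_0$ obtained from $0$ by applying, for $i=d,\ldots,1$, the maps
\[
Q\ \mapsto\ (Q+q_i)^{1/\beta_i}S_{\beta_i}/S'_{\beta_i},\qquad\beta_i:=e^{-(t_i-t_{i-1})},\quad t_0:=0,
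\]
with independent stable variables. At time $t_*$ we have $nN^A/N=Q(1+o_\pr(1))$. Since $n\to\infty$ and $n/N\to0$, the right-hand side of (\ref{eq_dual}) converges to $\me e^{-Q_0}$. For $x,q\ge0$,
\[
\me\exp\big(-xq^{1/\beta}S_\beta/S'_\beta\big)\ =\ \me\exp\big(-q(x/S'_\beta)^\beta\big).
\]
Applying this identity $d$ times gives $\me e^{-Q_0}=\me\exp(-\sum_iq_i\widetilde X_{t_i})$. The convergence of the finite-dimensional distributions follows. Finally, by Lemma \ref{lem_v}, for fixed $t>0$,
\[
\log v(n,t)-e^{-t}\log n\ \sim\ -\frac32e^{-t}(1-e^{-t})\frac{(\log n)^2}L,
\]
which proves the last assertion.
\end{proof}

\begin{proof} (of Theorem \ref{thm3})
For $t:=\log\chi(\log n)+x$, (\ref{eq_v}) gives $v(n,t)\to\exp(e^{-x})$. By Theorem \ref{thm1} (ii), $\pr(K_t^{(n)}=1)\to\exp(-e^{-x})$. For $n=N$ insert $\chi(L)=2L/e^2$.
\end{proof}

\subsection{Appendix}

We first locate the population. In the next proof the $N$-BBM may start with fewer than $N$ particles, in which case removals begin when there are $N+1$. The process is monotone (see \cite{bg,maillard}). That is, if one configuration has at least as many particles to the right of every point as another, then a coupling preserves this relation. Indeed, pair the particles by their rank from the right, let paired particles share Brownian increments and splitting times, and pair again after each split.

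\begin{lemma}\label{lem_front}
Start from any centered configuration. Then w.o.p.\ $|m_t|+|\log W_t-L|\le Cb$ for all $t\in[L^2,2L^2]$.
\end{lemma}

\begin{proof}
By Doob's inequality, w.o.p.\ the free weight stays below $Ne^b$ up to time $2L^2$. Since $Ne^{\mu m_t}\le W_t$, only the lower bound on $m_t$ remains to be shown.

\emph{Step 1: many particles.} Rank the initial positions, $x_1\ge x_2\ge\cdots$. There is an $i$ with $ie^{\mu x_i}\ge N/(1+L)$. If $i\ge e^{3b}$, put $k:=i\wedge\lfloor Ne^{-3b}\rfloor$ and $y:=x_i$. Otherwise $e^{\mu x_1}\ge Ne^{-4b}$. In this case, w.o.p., the process started from $x_1$ alone has at time $8b$ between $k:=\lceil e^{3b}\rceil$ and $N$ particles, all to the right of $y:=x_1-20b$. In both cases $ke^{\mu y}\ge Ne^{-Cb}$, and by monotonicity we may compare with the process started from $k$ particles at $y$.

Center this process, so that $y\in[3b,L-3b+1]$. By the first sentence of the proof, w.o.p.\ it has no removal above $2b$. By (\ref{eq_s1}) and (\ref{eq_s2}) for the strip $(2b,L-2b)$, w.o.p.\ its weight in $[3b,4b]$ is at least $NL^{-3}$ at all integer times in $[L^2/2,2L^2]$. Hence, w.o.p., the original process has at least $Ne^{-5b}$ particles to the right of $-Cb$ at every integer time $t\in[0.9L^2,2L^2]$.

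\emph{Step 2: the minimum is high at some time.} For each of these particles count the free descendants at time $t+12b$ whose lines have not dropped by $24b$. The counts are independent, with means at least $e^{6b}/2$ and second moments at most $2e^{12b}$. W.o.p.\ their sum exceeds $N$, so one of these lines has suffered a removal. Thus $m$ exceeds $-Cb$ at some stopping time in $[t,t+12b]$.

\emph{Step 3: it stays high.} It suffices to show that $m_0\ge0$ implies that w.o.p.\ $m_s>-40b-1$ for all $s\le13b$. The expected number of free particles at time $14b$ whose lines have visited $-40b$ is at most $2Ne^{7b}e^{-(26b)^2/(28b)}$. So w.o.p.\ at most $Ne^{-b}$ removals occur below $-40b$ before time $14b$. The removal times form a Poisson process of rate $N/2$. Hence, w.o.p., each subinterval of $[0,14b]$ of length $L^{-2}$ contains more than $Ne^{-b}$ removals. W.o.p.\ no free line oscillates by $1$ in such an interval, the expected number of exceptions being at most $N^2e^{-cL^2}$. If a living particle were at or below $-40b-1$ at time $s$, then all removals during $[s-L^{-2},s]$ would have occurred below $-40b$. This is a contradiction.
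\end{proof}

\begin{lemma}\label{lem_tame}
There is a constant $C_0$ such that, for any initial configuration, the configuration at any time $s\ge4L^2$ is tame w.o.p. With probability $1-o(1)$, its centered version satisfies $\sum_ie^{\mu x_i}s_L(x_i)\ge N/b$ and has weight at least $N/L$ in $[L^{0.9},2L^{0.9}]$.
\end{lemma}

\begin{proof}
By the Markov property we may assume that $s=4L^2$ and that the initial configuration is centered. Apply Lemma \ref{lem_front} at the multiples of $L^2$. W.o.p., for all $i\le2\sqrt L$ and $t\in[(i+1)L^2,(i+2)L^2]$,
\begin{equation}\label{eq_local}
|\mu m_t+L-\log W_{iL^2}|+|\log W_t-\log W_{iL^2}|\ \le\ Cb .
\end{equation}
So, for a suitable $w_1=Cb\sqrt L$, during $[L^2,2L^{5/2}]$ all living particles lie in $I^+:=(-w_1,L+w_1)$, and no removal occurs in $I^-:=(w_1,L-w_1)$.

We next find a time at which the weight is away from both ends. Put $\ell_1:=L/b^3$ and $s_i:=L^2+iL^2/b^2$ for $0\le i\le b^2$. Call step $i$ bad if the weight within distance $\ell_1$ of $\{0,L\}$ at time $s_i$ exceeds $W_{s_{i-1}}/10$. By (\ref{eq_m1}) this has conditional probability at most $C/b^2$. The probability of at least $k$ bad steps is thus at most $C^k/k!$. On the other hand $|\log W_{s_i}-L|\le Cb$, so any $3Cb$ consecutive steps include one with $W_{s_i}\ge W_{s_{i-1}}/2$. There are at least $cb$ such steps, and w.o.p.\ one of them is not bad. Hence w.o.p.\ there is a first time $\tau$ among the $s_i$ at which half of the weight lies in $[\ell_1,L-\ell_1]$.

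At time $\tau$ we have $cW_\tau/b^3\le Z_{I^-}\le W_\tau$ and $Z_{I^+}\le2Z_{I^-}$. From then on the living weight lies between $U^{I^-}$ and $U^{I^+}$. For both strips $|\lambda-\lambda_D|L^{5/2}\le Cb$. Use (\ref{eq_s1}), with Markov's inequality for $I^+$ and with (\ref{eq_s2}) for $I^-$. This gives w.o.p.\ $|\log W_{iL^2}-L|\le Cb$ for $3\le i\le2\sqrt L$. By (\ref{eq_local}), w.o.p.\ $|m_t|+|\log W_t-L|\le Cb$ on $[L^2,2L^{5/2}]$. Centering at time $4L^2$ only changes the constant. Markov's inequality for the conditional probability given that time yields tameness.

The same comparison at time $4L^2$ shows that, with probability $1-o(1)$, the total weight is at most $\sqrt b\,Z_{I^-}$. It also shows that the weights in $[L/3,2L/3]$ and $[1.2L^{0.9},1.8L^{0.9}]$ are at least $cZ_{I^-}$ and $cL^{-0.2}Z_{I^-}$. The last assertion follows.
\end{proof}

Finally, let $u_D(x)$ be the survival probability of a branching Brownian motion with branching rate $1/2$ and drift $-\mu_D$, started at $x\ge0$ and absorbed at $0$. It is known \cite{hhk} that $0<u_D<1$ on $(0,\infty)$ and
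\begin{equation}\label{eq_ode}
\tfrac12u_D''-\mu_Du_D'+\tfrac12u_D(1-u_D)\ =\ 0,\qquad u_D(0)=0,\quad u_D(\infty)=1 .
\end{equation}
We use two facts from \cite[Theorems 1 and 2]{bbs11}, rescaled to our branching rate. As $D\to\infty$, $u_D(D)$ converges to a limit in $(0,1)$. Moreover, there is a constant $c_*>0$ such that
\begin{equation}\label{eq_bbs}
u_D(x)\ \sim\ c_*De^{-\mu_D(D-x)}\sin(\pi x/D)\qquad\mbox{whenever $x=x(D)>0$ and $D-x\to\infty$.}
\end{equation}

\begin{lemma}\label{lem_wave}
Put $g_D:=-\log(1-u_D)$ and $A_D:=Du_D'(0)/\pi$. Then $A_D$ is continuous in $D$. Uniformly for $|D-L|\le3L^{0.8}$ we have $A_D\sim c_*Le^{-D}$ and
\[
g_D(x)\ =\ A_De^{\mu_Dx}\big(s_D(x)+O(b/L)\big),\qquad0\le x\le2L .
\]
For $x\le D-b$ the error $O(b/L)$ can be replaced by $O(L^{-10})$.
\end{lemma}

\begin{proof}
The curve $(u_D,u_D')$ is a branch of the stable manifold of the saddle $(1,0)$ of (\ref{eq_ode}), traced back to its first crossing of the axis $u=0$. The manifold depends continuously on $\mu_D$ and the crossing is transversal. So $A_D$ is continuous.

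The function $f(x):=e^{-\mu_Dx}u_D(x)$ solves $f''+(\pi/D)^2f=u_Df$. Hence
\[
f(x)\ =\ A_D\sin\frac{\pi x}D+\frac D\pi\int_0^x\sin\frac{\pi(x-y)}D\,u_D(y)f(y)\,\dd y .
\]
On $[0,D-b]$ we have $u_D\le u_D(D-b)\le Cbe^{-b}$ by (\ref{eq_bbs}). It follows that $f\le2A_D$ and $|f-A_Ds_D|\le CL^2be^{-b}A_D$ on this interval. This gives the claim for $x\le D-b$. Comparison with (\ref{eq_bbs}) at $x=D-b$ gives $A_D\sim c_*Le^{-D}$.

For $x\ge D-b$ it suffices to show that $g_D(x)\le Cbe^{x-D}$. On $[D-b,D]$ this follows from (\ref{eq_bbs}) and $u_D(D)\le1-c$. A particle at $x>D$ reaches $D$ without splitting with probability at least $e^{-(x-D)}$. Therefore $g_D(x)\le g_D(D)+x-D\le Ce^{x-D}$.
\end{proof}

\end{document}
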